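\documentclass{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\def\eps{\epsilon}
\def\E{\mathcal{E}}
\def\K{\mathcal{K}}
\def\Y{\mathcal{Y}}
\def\e{\mathbf{e}}
\def\n{\mathbf{n}}
\def\ecc{\mathsf{e}}
\def\Id{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\diag}{diag}

\title{Unbounded Spin-Up of a Triaxial Satellite: Arnold Diffusion with Optimal Growth Rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a rigid body with three distinct moments of inertia, whose centre of mass describes a Keplerian ellipse and whose attitude is driven by the gravity-gradient torque. We prove that, for every such body and every nonzero eccentricity, there are motions whose energy tends to infinity like $t/\log t$, and that no motion gains energy at a faster order. In fact, any function that is large enough and varies slowly enough is, up to a bounded error, the energy of a motion. On a circular orbit the energy is bounded. In that case we construct motions with large angular momentum $G$ whose obliquity passes from nearly $0$ to nearly $\pi$ in a time of order $G\log G$, which is again optimal. The proofs rest on a shadowing argument near a normally hyperbolic invariant manifold at infinite spin. They require no smallness, genericity or numerical assumption.
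\end{abstract}

\section{Introduction}

The rotation of a rigid satellite on a prescribed Keplerian orbit is one of the classical problems of Celestial Mechanics. The averaging theory of Beletskii and Chernous'ko \cite{Bel,Che} describes fast rotations. In the first approximation the angular momentum precesses about the normal to the orbit, while its modulus, its obliquity and the kinetic energy stay constant. It is natural to ask whether these conservation laws persist for all time and, in particular, whether the gravity-gradient torque can spin a satellite up without bound. The answer to the last question is negative on a circular orbit, because of the Jacobi integral. It is also negative in the planar spin-orbit problem, where KAM curves confine the angular velocity \cite{Levi}. The spatial problem has three and a half degrees of freedom, so Arnold diffusion \cite{Arn} is possible. Chierchia and Gallavotti proposed the drift of the spin axis of an axisymmetric planet as a physical instance of this phenomenon (see \cite{CG} and its erratum). To our knowledge, it has not been decided for any rigid body whether the spin can be unbounded.

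The question belongs to the family of Mather's acceleration problem, in which a time-periodic potential is added to a geodesic flow. If the geodesic flow has a hyperbolic periodic orbit with a transverse homoclinic orbit, and the potential satisfies a generic condition, then some orbits have unbounded energy \cite{BT,DLS}, and the growth can be made linear in time \cite{Pif,GT,GL17}. These theorems do not apply to the satellite. The geodesic flow is that of the free rigid body, whose separatrices coincide, and the potential is given. Moreover, the system remains integrable when the potential is frozen in time \cite{Bog}, so the leading Melnikov function vanishes identically. The closest earlier result that we know is due to Dettmann, Fain and Turaev \cite{DFT}. They obtain unbounded energy for the billiard in a periodically moving ellipse, to whose boundary a small quartic deformation is added. As in their work, the homoclinic orbits that we use are available only during part of the period.

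In this paper we answer the question for all triaxial bodies:
\begin{itemize}
\item On every elliptic orbit there are motions of unbounded energy. The energy can be prescribed as a function of time, up to a bounded error.
\item The largest possible order of growth is exactly $t/\log t$. Thus the linear growth of Mather's problem does not occur.
\item On a circular orbit a fast prograde rotation can become retrograde, and we determine the order of the shortest time in which this can happen.
\end{itemize}

Our shadowing argument is related to the method of correctly aligned windows, which Gidea and de la Llave applied to Arnold diffusion in \cite{GL06}. Clarke, Fejoz and Guardia \cite{CFG} extended it to polynomially small splitting and twist, and showed that, along finite chains, some slow variables may be left uncontrolled. We also leave slow variables uncontrolled, namely the direction of the angular momentum. In place of windows we iterate short curves of bounded slope, which allows infinite chains and needs no twist condition. The logarithm in our estimates is the time spent near a saddle, as in the optimal diffusion times for a priori unstable systems \cite{BBB,Tre}.

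\section{Set-up, Assumptions, and Results}

\subsection{Definitions}

Let $I=\diag(I_1,I_2,I_3)$ be the inertia tensor of the body, with $I_j>0$, and let $A=I^{-1}=\diag(A_1,A_2,A_3)$. We write $\e_1,\e_2,\e_3$ for the standard basis of $\mathbb{R}^3$, $v_\times$ for the matrix of $w\mapsto v\times w$, and $\mathbb{T}=\mathbb{R}/2\pi\mathbb{Z}$. The state of the body consists of its attitude $R\in SO(3)$ and its angular momentum $L\in\mathbb{R}^3$ in space. Put
\[
M=R^TL,\qquad J=RIR^T .
\]
A \emph{tidal field} is a $C^\infty$ map $Q$ from $\mathbb{T}$ to the traceless symmetric $3\times3$ matrices. The energy of the body is
\[
H=\tfrac12M\cdot AM+\tr(Q(t)J),
\]
and the equations of motion are
\begin{equation}\label{eq_motion}
\dot R=R\,(AM)_\times,\qquad \dot L_\times=2[J,Q(t)].
\end{equation}
Equivalently $\dot M=M\times AM+N(R,t)$, where $N=R^T\dot L$ is smooth and bounded. Solutions therefore exist for all time.

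Suppose that the centre of mass moves on a Keplerian orbit with eccentricity $\ecc\in[0,1)$, unit normal $\n$, semimajor axis $1$ and period $2\pi$. Denote its position by $r(t)\gamma(t)$, where $|\gamma|=1$. The \emph{Keplerian tidal field} is
\begin{equation}\label{eq_kepler}
Q(t)=\frac{3}{2r^3}\left(\gamma\gamma^T-\tfrac13\Id\right).
\end{equation}
For this field \eqref{eq_motion} gives the usual torque $\dot L=3r^{-3}\gamma\times J\gamma$.

When $L\neq0$ we define
\[
G=|L|,\qquad \ell=L/G,\qquad m=M/G,\qquad F=m\cdot Am-A_2 ,
\]
so that $\ell=Rm$. The \emph{obliquity} is the angle between $\ell$ and $\n$. Finally let
\[
q(t,\ell)=Q(t)\ell\cdot\ell,\qquad q_t(t,\ell)=\dot Q(t)\ell\cdot\ell .
\]
The letters $c,C$ denote positive constants which may change from line to line. These constants, and those implied by $O(\cdot)$, depend only on $I$, $Q$ and any other data fixed in the statement at hand.

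\subsection{Statement of Theorems \ref{thm_track} and \ref{thm_upper}}

We use the following assumptions.
\begin{enumerate}[{[}{A}1{]}]
\item The body is triaxial: $I_1<I_2<I_3$.
\item For every $t$, the matrix $\dot Q(t)$ has three distinct eigenvalues.
\item For every $\ell\in S^2$, the function $t\mapsto q(t,\ell)$ is not constant.
\end{enumerate}

\begin{lemma}\label{lem_kepler}
The Keplerian tidal field satisfies [A2] for $0\le\ecc<1$, and [A3] for $0<\ecc<1$. If $\ecc=0$, then $q(\cdot,\ell)$ is constant only for $\ell=\pm\n$.
\end{lemma}

\begin{proof}
Let $\rho=r^{-3}$, let $\phi$ be the true anomaly, and let $\gamma^\perp=\n\times\gamma$. Up to a multiple of the identity, $\frac23\dot Q$ equals
\[
\dot\rho\,\gamma\gamma^T+\rho\dot\phi\left(\gamma^\perp\gamma^T+\gamma(\gamma^\perp)^T\right).
\]
This matrix annihilates $\n$, and its other two eigenvalues have product $-\rho^2\dot\phi^2<0$. This gives [A2].

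We have $q=\frac32\rho\left((\gamma\cdot\ell)^2-\frac13\right)$, from which the claim for $\ecc=0$ is clear. Let $\ecc>0$. The last factor takes the same value at $\phi$ and $\phi+\pi$, whereas $\rho$ does so only if $\cos\phi=0$. If $q(\cdot,\ell)$ were constant, we would therefore have $(\gamma\cdot\ell)^2\equiv\frac13$. But $\gamma\cdot\ell$ vanishes for some $\phi$.
\end{proof}

\begin{theorem}\label{thm_track}
Assume [A1--3]. There are $c_*,C_*>0$ and $E_*>2$ with the following property. For every $C^1$ function $E:[0,\infty)\to[E_*,\infty)$ such that
\[
|\dot E(t)|\le\frac{c_*}{\log E(t)}\qquad\text{for all }t\ge0,
\]
there is a solution of \eqref{eq_motion} satisfying
\[
|H(t)-E(t)|\le C_*\qquad\text{for all }t\ge0 .
\]
\end{theorem}

\begin{theorem}\label{thm_upper}
Assume [A1]. There is $C^*>0$ such that every solution of \eqref{eq_motion} satisfies
\[
\limsup_{t\to\infty}\frac{H(t)\log t}{t}\le C^* .
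\]
\end{theorem}

A solution of $\dot E=c/\log E$ is asymptotic to $ct/\log t$. Theorem \ref{thm_track} also allows functions $E$ which make larger and larger slow oscillations. Together with Lemma \ref{lem_kepler}, this gives the following.

\begin{corollary}
Consider any triaxial satellite on any Keplerian orbit with $0<\ecc<1$. For every $c\in(0,c_*]$ there is a motion with $H(t)\sim ct/\log t$, and no motion has a faster order of growth. There are also motions with
\[
\liminf_{t\to\infty}H(t)<\limsup_{t\to\infty}H(t)=\infty .
\]
\end{corollary}

\begin{remark}
Since $H$ is comparable to $G^2$ for large $G$, the optimal order of growth of the spin is $\sqrt{t/\log t}$. The theorems concern the model in which the orbit is prescribed and so acts as an unlimited source of energy. We make no claim about the measure of the set of unbounded motions, or about axisymmetric bodies.
\end{remark}

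\subsection{Statement of Theorem \ref{thm_circ}}

If $\ecc=0$ then $H-L\cdot\n$ is a first integral, and all motions are bounded. In particular [A3] cannot be dropped from Theorem \ref{thm_track}. The instability appears instead in the obliquity.

\begin{theorem}\label{thm_circ}
Assume [A1], let $Q$ be given by \eqref{eq_kepler} with $\ecc=0$, and fix $\eta\in(0,\pi/4)$. There are $c,C>0$ such that the following holds for all sufficiently large $G_0$.
\begin{enumerate}[(i)]
\item There are a solution with $G(0)=G_0$ and a time $0<t_1\le CG_0\log G_0$ such that the obliquity is at most $\eta$ at time $0$ and at least $\pi-\eta$ at time $t_1$. Moreover $|G(t)-G_0|\le C$ on $[0,t_1]$.
\item If a solution has $G(0)=G_0$ and obliquity at most $\eta$ at time $0$, then its obliquity is less than $\pi/2$ for $0\le t\le cG_0\log G_0$.
\end{enumerate}
\end{theorem}

\subsection{Heuristic Description of the Proofs}

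A fast body is almost free. Its rotation about the middle axis is hyperbolic, and along a separatrix the body turns over in a time of order $1/G$. We call such a passage an \emph{excursion}. A bounded correction of $H$ turns out to be almost constant between excursions, and an excursion at time $t$ changes it by about a constant times $q_t(t,\ell)/G$. Since $q_t$ has zero mean in $t$, energy is gained only if the excursions are distributed unevenly over the period. Near the separatrices, consecutive excursions are separated by a time of order at least $\log G/G$. This suggests a gain of order $1/\log G$ per period, and hence the rate $t/\log t$.

To achieve this gain we need transverse homoclinic orbits. The separatrices split only at order $G^{-3}$. The splitting function is the sum of a multiple of $q_t$ and of a term which oscillates with the angle of rotation about $\ell$. By [A2] the oscillating term never vanishes identically, so transverse homoclinic orbits exist whenever $|q_t|$ is small, whatever the value of $\ell$. By [A3], in every period there is an interval of times in which $q_t$ is small and has a chosen sign. We let the body wait near its middle axis until this interval begins, and then let it turn over as often as possible.

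The paper is organised as follows. Section \ref{sec_integrals} introduces the corrected energy and a function which measures the splitting. Section \ref{sec_coords} describes the invariant manifolds at infinite spin. Theorems \ref{thm_track}, \ref{thm_upper} and \ref{thm_circ} are proved in Sections \ref{sec_track}, \ref{sec_upper} and \ref{sec_circ} respectively. Assumption [A1] is in force throughout.

\section{Almost Conserved Quantities}\label{sec_integrals}

Let $B=(\det I)J^{-1}$, let $a=R\e_2$ be the middle axis in space, and define
\[
\kappa=\frac{(I_2-I_1)(I_3-I_2)}{I_2}>0 .
\]
Comparing diagonal entries, we find that
\begin{equation}\label{eq_kappa}
I+I_1I_3A=(I_1+I_3)\Id-\kappa\,\e_2\e_2^T .
\end{equation}
Since the torque is bounded and $F$ is an integral of the free body, for $G\ge1$ we have
\begin{equation}\label{eq_slow}
|\dot G|\le C,\qquad |\dot\ell|\le C/G,\qquad |\dot F|\le C/G .
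\end{equation}

The function $K$ in the next lemma is the classical Clebsch--Brun integral of the frozen system. Both $K$ and the commutator identity belong to the theory of the rigid body in a quadratic potential \cite{Bog}.

\begin{lemma}\label{lem_clebsch}
Let $K=\frac12G^2-\tr(QB)$. Along solutions,
\[
\dot B=[J,L_\times],\qquad \dot H=\tr(\dot QJ),\qquad \dot K=-\tr(\dot QB).
\]
\end{lemma}

\begin{proof}
Let $\omega=RAM$, so that $\dot J=[\omega_\times,J]$ and $\dot B=[\omega_\times,B]$. In the principal frame, $B_{jj}-B_{ii}=-I_k(I_j-I_i)$ and $(L_\times)_{ij}=I_k(\omega_\times)_{ij}$ whenever $i,j,k$ are distinct. Hence $[\omega_\times,B]=-[L_\times,J]$.

Next, for any vector $v$,
\begin{equation}\label{eq_work}
v\cdot\dot L=-\tfrac12\tr(v_\times\dot L_\times)=-\tr(Q[v_\times,J]).
\end{equation}
Taking $v=\omega$ gives $\frac{d}{dt}\frac12M\cdot AM=-\tr(Q\dot J)$. Taking $v=L$ gives $\frac{d}{dt}\frac12G^2=\tr(Q\dot B)$. The formulas for $\dot H$ and $\dot K$ follow.
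\end{proof}

\begin{lemma}\label{lem_energy}
There is a function $\E$, defined for $G\ge1$, such that $\E-H$ is a smooth function of $(m,R,t,1/G)\in S^2\times SO(3)\times\mathbb{T}\times[0,1]$ and
\begin{equation}\label{eq_energy}
\dot\E=\frac{3\kappa}{2}\,q_t(t,\ell)\,(1-m_2^2)+O(1/G).
\end{equation}
\end{lemma}

\begin{proof}
On traceless symmetric matrices, the operator $Z\mapsto[\ell_\times,Z]$ is skew-adjoint for the trace inner product. Its kernel is spanned by $P=\ell\ell^T-\frac13\Id$. Since $\tr(\dot QP)=q_t$ and $\tr P^2=\frac23$, there is a unique traceless symmetric matrix $Z=Z(t,\ell)$, orthogonal to $P$, such that
\[
\dot Q=\tfrac32q_tP+[\ell_\times,Z].
\]
It depends smoothly on $(t,\ell)$, because the operator has constant rank. By Lemma \ref{lem_clebsch},
\[
\tr([\ell_\times,Z]J)=\tr(Z[J,\ell_\times])=G^{-1}\tr(Z\dot B).
\]
By \eqref{eq_kappa},
\[
\tr(PJ)=m\cdot Im-\tfrac13\tr I=\kappa(1-m_2^2)+k(F),
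\]
where $k(F)=I_2-\frac13\tr I-I_1I_3F$. Therefore
\[
\dot H=\frac{3\kappa}{2}q_t(1-m_2^2)+\frac32k(F)q_t+\frac{\tr(Z\dot B)}{G}.
\]
Define $\E=H-\frac32k(F)q-G^{-1}\tr(ZB)$. By \eqref{eq_slow}, the terms of $\dot\E$ which contain $\dot F$, $\dot\ell$ or $\frac{d}{dt}(Z/G)$ are $O(1/G)$. This proves \eqref{eq_energy}.
\end{proof}

In particular $\E-H$ is bounded, and $\E$ is comparable to $G^2$ when $G$ is large.

\begin{lemma}\label{lem_h}
The function $h=\frac12G^2F-\kappa\left(Qa\cdot a-q(t,\ell)\right)$ satisfies, for $G\ge1$,
\[
\dot h=-\kappa\left(\dot Qa\cdot a-q_t(t,\ell)\right)+O(1/G).
\]
\end{lemma}

\begin{proof}
By \eqref{eq_kappa}, $J+B/I_2=(I_1+I_3)\Id-\kappa aa^T$. Since $\tr Q=0$, it follows that $h=H-K/I_2+\kappa q$, and that the derivative of $H-K/I_2$ is $-\kappa\dot Qa\cdot a$. Now use \eqref{eq_slow}.
\end{proof}

\section{Coordinates and Estimates}\label{sec_coords}

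\subsection{The System at Infinite Spin}

In the spirit of McGehee \cite{McG}, we set $\eps=1/G$ and introduce the fast time $ds=G\,dt$. With a prime denoting $d/ds$, equations \eqref{eq_motion} become
\begin{equation}\label{eq_fast}
\begin{aligned}
m'&=m\times Am+\eps^2\left(N-(N\cdot m)m\right),&\quad R'&=R\,(Am)_\times,\\
t'&=\eps,&\quad \eps'&=-\eps^3\,N\cdot m .
\end{aligned}
\end{equation}
This system is smooth on $S^2\times SO(3)\times\mathbb{T}\times\mathbb{R}$. On the invariant set $\{\eps=0\}$ it describes the free body, and $t,\ell,F$ are first integrals there.

The Euler equation $m'=m\times Am$ has saddles at $\pm\e_2$, with eigenvalues $\pm\lambda$, where $\lambda=\sqrt{(A_1-A_2)(A_2-A_3)}$. Direct substitution shows that
\begin{equation}\label{eq_separatrix}
m(s)=\sech(\lambda s)\,w-\tanh(\lambda s)\,\e_2,\qquad
w=\frac{\left(\sqrt{A_2-A_3},\,0,\,-\sqrt{A_1-A_2}\right)}{\sqrt{A_1-A_3}},
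\end{equation}
is a heteroclinic solution, on which $F=0$. Along it $a\cdot\ell=m_2$ and $a'=(RAm)\times a$. The azimuth of $a$ about $\ell$ therefore has derivative
\[
\frac{\ell\cdot(a\times a')}{1-m_2^2}=\frac{m\cdot Am-A_2m_2^2}{1-m_2^2}=A_2 .
\]
With $b=a(0)$ and $b^\perp=\ell\times b$, we obtain
\begin{equation}\label{eq_axis}
a(s)=-\tanh(\lambda s)\,\ell+\sech(\lambda s)\left(\cos(A_2s)\,b+\sin(A_2s)\,b^\perp\right).
\end{equation}

Let $S=\diag(1,-1,-1)$. The involution $(m,R)\mapsto(Sm,RS)$ has no fixed points, commutes with \eqref{eq_fast}, and exchanges the two saddles. It preserves $L,J,F,m_2^2,H,\E$ and $h$. From now on we identify the points that it relates. The orbits \eqref{eq_separatrix} then become homoclinic to $\{m=\e_2,\ \eps=0\}$.

\subsection{Coordinates near the Invariant Manifold}

We use the following form of the persistence theorem for normally hyperbolic manifolds \cite{Fen71,Fen77,HPS}.

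\begin{theorem}\label{thm_fenichel}
Let $X_\delta$ be a smooth family of $C^\infty$ vector fields on a compact manifold. Suppose that $X_0$ has a compact invariant submanifold $\Lambda_0$ on which its flow is isometric. Suppose also that the tangent bundle along $\Lambda_0$ has an invariant splitting $T\Lambda_0\oplus E^s\oplus E^u$, where $E^s$ is exponentially contracted and $E^u$ is exponentially expanded. Fix $k\in\mathbb{N}$. For small $\delta$, the maximal invariant set of $X_\delta$ in a fixed neighbourhood of $\Lambda_0$ is a normally hyperbolic manifold $\Lambda$. This manifold, its local stable and unstable manifolds, and their projections onto $\Lambda$ along the strong leaves are of class $C^k$. As $\delta\to0$ they converge in $C^k$ to the corresponding objects for $X_0$.
\end{theorem}

\begin{lemma}\label{lem_coords}
There is $\delta>0$ for which the following holds, after \eqref{eq_fast} is modified outside $\{|\eps|\le\delta\}$ and the $\eps$-axis is closed up into a circle. The flow has a compact invariant manifold $\Lambda$, which is a graph
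\[
m=\e_2+O(\eps^2)
\]
over the space $\Y$ of the variables $(R,t,\eps)$. For small $\varrho>0$ there are $C^8$ coordinates $(u,v,y)\in[-\varrho,\varrho]^2\times\Y$ near $\Lambda$, with $y=(R,t,\eps)$ on $\Lambda$, in which the system is
\begin{equation}\label{eq_box}
u'=\alpha u,\qquad v'=-\beta v,\qquad y'=Y(y)+uv\,W .
\end{equation}
Here $\alpha,\beta,W$ are $C^2$ functions of $(u,v,y)$, and $|\alpha-\lambda|,|\beta-\lambda|\le\lambda/100$. Moreover, for some Riemannian metric on $\Y$ and all tangent vectors $V$, we have $|\langle\nabla_VY,V\rangle|\le\frac{\lambda}{100}|V|^2$.
\end{lemma}

\begin{proof}
Choose a smooth function $\chi$ on $\mathbb{R}/4\mathbb{Z}$ such that $\chi(\xi)=\xi$ on $[-1,1]$. Replace $\eps$ by $\delta\chi(\xi)$ in the equations for $m$ and $t$, and replace the last equation by $\xi'=-\delta^2\chi(\xi)^3N\cdot m$. The resulting field $X_\delta$ lives on a compact manifold. For $|\xi|\le1$ it agrees with \eqref{eq_fast}, with $\eps=\delta\xi$.

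For $\delta=0$, the flow on $\Lambda_0=\{m=\e_2\}$ is $R\mapsto R\exp(sA_2(\e_2)_\times)$. It is isometric for the product of a bi-invariant metric on $SO(3)$ and the flat metric in $(t,\xi)$. The equation for $m$ decouples and has a saddle at $\e_2$. Hence Theorem \ref{thm_fenichel} applies, and we take $k=8$.

Let $u$ and $v$ be defining functions of $W^s_{\mathrm{loc}}(\Lambda)$ and $W^u_{\mathrm{loc}}(\Lambda)$, chosen $C^8$-close to defining functions for $\delta=0$ which depend only on $m$. Let $y$ be a retraction onto $\Lambda\simeq\Y$ which extends the strong stable and strong unstable projections. These are the Fenichel coordinates (see \cite{JT}). By invariance, $u'$ vanishes on $\{u=0\}$, $v'$ vanishes on $\{v=0\}$, and $y'-Y(y)$ vanishes on both sets, where $Y$ is the field on $\Lambda$. This gives \eqref{eq_box}. For $\delta=0$ we have $\alpha=\beta=\lambda$ on $\Lambda_0$, and $Y$ is a Killing field. The inequalities follow by fixing $\delta$ small and then taking $\varrho$ small.

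The flow on $\{\eps=0\}$ does not depend on $\delta$, so $\{m=\e_2,\ \eps=0\}\subset\Lambda$. Write the graph as $m=\e_2+\eps\mu(R,t)+O(\eps^2)$. The terms of order $\eps$ in the invariance equation say that, along each orbit in $\Lambda\cap\{\eps=0\}$, the vector $\mu$ solves the Euler equation linearised at $\e_2$. A bounded solution of that equation is zero, so $\mu=0$.
\end{proof}

Consider an orbit which starts with a small value $\eps>0$. During a fast time $O(1/\eps)$ this variable changes only by a factor $1+O(\eps)$. Such orbit segments, which are the only ones that we finally use, are therefore solutions of the unmodified system. We also record that, in the box of Lemma \ref{lem_coords},
\begin{equation}\label{eq_near}
|m-\e_2|\le C\left(|u|+|v|+\eps^2\right).
\end{equation}

The next lemma is a quantitative exchange lemma (compare \cite{JT}). Its proof fixes the value of $\varrho$. Put $K_0=20/\lambda$.

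\begin{lemma}\label{lem_passage}
Let $\eps>0$ be small, and let $u_0\mapsto(u_0,\varrho,y_0(u_0))$, $0<u_0\le\eps^{11}$, be a $C^1$ curve with $|dy_0/du_0|\le\eps^{-5}$. For every $T\ge K_0\log(1/\eps)$ there is exactly one $u_0$ whose orbit under \eqref{eq_box} reaches $\{u=\varrho\}$ at time $T$. Both $u_0$ and the exit point $(\varrho,v(T),y(T))$ are $C^1$ functions of $T$, and
\[
|v(T)|+\left|\frac{dv}{dT}\right|+\left|\frac{dy}{dT}-Y(y(T))\right|\le\eps^{10}.
\]
\end{lemma}

\begin{proof}
Let $T=T(u_0)$ be the exit time. For $0\le s\le T$,
\begin{equation}\label{eq_uv}
0<u(s)\le\varrho e^{-0.99\lambda(T-s)},\qquad 0<v(s)\le\varrho e^{-0.99\lambda s}.
\end{equation}
Also $u_0\ge\varrho e^{-1.01\lambda T}$. Hence $T\ge(10/\lambda)\log(1/\eps)$ on the whole curve, $T\to\infty$ as $u_0\to0$, and $T(\eps^{11})<K_0\log(1/\eps)$.

Let $p(s),\tilde p(s),V(s)$ be the derivatives of $\log u(s),\log v(s),y(s)$ with respect to $\log u_0$. Then $p(0)=1$, $\tilde p(0)=0$ and $|V(0)|\le\eps^{-5}u_0$. The variational equations give
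\begin{align*}
|p'|+|\tilde p'|&\le C(u+v)\left(|p|+|\tilde p|\right)+C|V|,\\
|V|'&\le\tfrac{\lambda}{100}|V|+Cuv\left(|p|+|\tilde p|+|V|\right),
\end{align*}
where $C$ does not increase when $\varrho$ is decreased. By \eqref{eq_uv} we have $uv\le\varrho^2e^{-0.99\lambda T}$ and $\int_0^T(u+v)\,ds\le3\varrho/\lambda$. As long as $|p|+|\tilde p|\le2$, it follows that
\[
|V|\le e^{0.02\lambda T}\left(\eps^{-5}+CT\right)e^{-0.99\lambda T}\le C\eps^{-5}e^{-0.9\lambda T},
\]
and consequently
\[
|p-1|+|\tilde p|\le C\varrho+CT\eps^{-5}e^{-0.9\lambda T}.
\]
We fix $\varrho$ so that the first term on the right is at most $\frac14$. The second term is at most $\frac14$ for small $\eps$. By continuity, these estimates hold on all of $[0,T]$.

Differentiating $u(T)=\varrho$, we find $dT/d\log u_0=-p/\alpha<0$. This proves the existence, uniqueness and regularity of $u_0$. At the exit point,
\[
\frac{dy}{dT}=Y+uvW-\frac{\alpha V}{p},\qquad \frac{dv}{dT}=-\left(\beta+\frac{\alpha\tilde p}{p}\right)v .
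\]
The sum to be estimated is thus at most $C\eps^{-5}e^{-0.9\lambda T}$, which is at most $C\eps^{13}$ when $T\ge K_0\log(1/\eps)$.
\end{proof}

\subsection{Splitting of the Separatrices}\label{sec_splitting}

Let $\Sigma$ be the part of $\{m_2=0\}$ where $m$ is close to $w$ and $|\eps|$ is small. It is transverse to the flow. We use on $\Sigma$ the coordinates $(F,z)$, where $z=(R,t,\eps)$.

Choose the signs of $u$ and $v$ so that the orbits \eqref{eq_separatrix} leave the box through $\{u=\varrho\}$ and enter it through $\{v=\varrho\}$. Near the compact sets where these orbits cross the sections, the flow defines $C^8$ diffeomorphisms
\[
P^{\mathrm{out}}:\{u=\varrho\}\to\Sigma,\qquad P^{\mathrm{in}}:\Sigma\to\{v=\varrho\},
\]
with bounded transit times. Let $W^u\subset\Sigma$ be the image of $\{v=0\}$ under $P^{\mathrm{out}}$, and let $W^s\subset\Sigma$ be the preimage of $\{u=0\}$ under $P^{\mathrm{in}}$. Both are transverse to $\{\eps=0\}$ and meet it in $\{F=0\}$. For small $|\eps|$ they are therefore $C^8$ graphs $F=F^u(z)$ and $F=F^s(z)$, with $F^{u},F^{s}=O(\eps)$.

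A point $z=(R,t,0)$ is determined by $t$ and by the orthonormal pair $\ell=Rw$, $b=R\e_2$. We denote by $\mathcal{C}(t,\ell)$ the circle of such points with given $t$ and $\ell$.

\begin{lemma}\label{lem_splitting}
We have $F^u-F^s=\eps^3d(z)$, where $d$ is of class $C^5$. With $\nu=A_2/\lambda$, the value of $d$ at $\eps=0$ is
\begin{equation}\label{eq_d}
\frac{2\kappa}{\lambda}\left[3q_t(t,\ell)+\frac{2\pi\nu}{\cosh(\pi\nu/2)}\,\dot Q\ell\cdot b^\perp-\frac{\pi\nu}{\sinh\pi\nu}\left(\dot Qb\cdot b-\dot Qb^\perp\cdot b^\perp\right)\right].
\end{equation}
\end{lemma}

\begin{proof}
The function
\[
f=\eps^2h=\tfrac12F-\kappa\eps^2\left(Qa\cdot a-q\right)
\]
is smooth across $\{\eps=0\}$. On $\Lambda$ we have $F=O(\eps^4)$ and $a-\ell=O(\eps^2)$, so $f=O(\eps^4)$ there. By Lemma \ref{lem_h}, for $\eps>0$,
\begin{equation}\label{eq_f}
f'=-\kappa\eps^3g+O(\eps^4)+O(\eps^2|f|),\qquad g=\dot Qa\cdot a-q_t .
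\end{equation}

Fix $(R,t)$, and let $x^u\in W^u$ and $x^s\in W^s$ be the points with $z=(R,t,\eps)$, where $\eps>0$ is small. Put $s_*=(5/\lambda)\log(1/\eps)$. The backward orbit of $x^u$ is at distance $O(e^{-0.9\lambda|s|})$ from $\Lambda$. Hence $f=O(\eps^4)$ at $s=-s_*$. Moreover, by \eqref{eq_near},
\[
|g|\le C\left(e^{-0.9\lambda|s|}+\eps^2\right)\qquad\text{on }[-s_*,0].
\]
Gronwall's inequality applied to \eqref{eq_f} gives $f=O(\eps^3)$ on this interval, and then
\[
f(x^u)=-\kappa\eps^3\int_{-s_*}^0g\,ds+o(\eps^3).
\]
As $\eps\to0$, the orbit converges on bounded intervals to the orbit \eqref{eq_separatrix}, \eqref{eq_axis}, on which $t$ and $\ell$ are constant. By dominated convergence the integral tends to $\int_{-\infty}^0g\,ds$, evaluated on that orbit. In the same way $\eps^{-3}f(x^s)\to\kappa\int_0^\infty g\,ds$. On $\Sigma$ we have $\partial_Ff=\frac12+O(\eps^2)$, and so
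\[
\lim_{\eps\to0^+}\eps^{-3}(F^u-F^s)=-2\kappa\int_{\mathbb{R}}g\,ds .
\]
By Taylor's theorem, $F^u-F^s$ is $\eps^3$ times a $C^5$ function.

It remains to compute the integral. Since $\tr\dot Q=0$, we have $\dot Qb\cdot b+\dot Qb^\perp\cdot b^\perp=-q_t$. We substitute \eqref{eq_axis} into $g$ and write $x=\lambda s$. The even part of $g$ is
\begin{align*}
&-\tfrac32q_t\sech^2x-2\,(\dot Q\ell\cdot b^\perp)\tanh x\sech x\sin\nu x\\
&\qquad+\tfrac12\left(\dot Qb\cdot b-\dot Qb^\perp\cdot b^\perp\right)\sech^2x\cos2\nu x .
\end{align*}
Formula \eqref{eq_d} follows from $\int_{\mathbb{R}}\sech^2x\,dx=2$ and
\[
\int_{\mathbb{R}}\tanh x\sech x\sin\nu x\,dx=\frac{\pi\nu}{\cosh(\pi\nu/2)},\qquad
\int_{\mathbb{R}}\sech^2x\cos2\nu x\,dx=\frac{2\pi\nu}{\sinh\pi\nu}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem_zero}
Assume [A2]. There are $\theta_0,c>0$ with the following property. If $|q_t(t,\ell)|\le\theta_0$, then $d$ has a zero on $\mathcal{C}(t,\ell)$ at which its derivative along the circle has modulus at least $c$.
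\end{lemma}

\begin{proof}
As a function of the angle of $b$ about $\ell$, the three terms in \eqref{eq_d} are harmonics of orders $0$, $1$ and $2$. The first harmonic vanishes identically only if $\ell$ is an eigenvector of $\dot Q$. The second vanishes identically only if the quadratic form $\dot Q$ is constant on the unit circle of $\ell^\perp$. If both vanished, $\dot Q$ would have a multiple eigenvalue, contrary to [A2].

Suppose that $q_t(t,\ell)=0$. Then $d$ is a nonzero trigonometric polynomial of degree at most $2$ with zero mean. It changes sign, so it has at least two zeros of odd multiplicity. As it has at most four zeros counted with multiplicity, one of these is simple. Simple zeros persist under small changes of $(t,\ell)$, and the lemma follows from the compactness of $\{q_t=0\}\subset\mathbb{T}\times S^2$.
\end{proof}

\section{Proof of Theorem \ref{thm_track}}\label{sec_track}

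The proof has three parts. We first construct one excursion at a prescribed time. We then combine excursions into a cycle, which lasts about one orbital period and changes the energy in a prescribed direction. Finally we concatenate infinitely many cycles. The first two parts use only [A1] and [A2].

From now on we use on $\Sigma$ the coordinates $(\zeta,z)$, where $\zeta=F-F^s(z)$. Thus $W^s=\{\zeta=0\}$.

\begin{definition}
An \emph{admissible curve of size $\eps>0$} is a $C^1$ curve
\[
\Gamma=\left\{(\zeta,z(\zeta)):|\zeta|\le\eps^{10}\right\}\subset\Sigma
\]
such that the last coordinate of $z(0)$ is $\eps$ and $|dz/d\zeta|\le\eps^{-4}$. Its \emph{centre} is the point $(0,z(0))$.
\end{definition}

On an admissible curve we have $F=O(\eps)$, and each of $F,R,t,\eps,\ell$ varies by $O(\eps^6)$. By Lemma \ref{lem_energy}, $\E$ is the sum of $\frac12\eps^{-2}(A_2+F)$ and a smooth function, so it varies by $O(\eps^3)$.

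\subsection{Construction of One Excursion}

\begin{lemma}\label{lem_step}
Let $\Gamma$ be an admissible curve of sufficiently small size $\eps$, and let $t_0,\ell_0$ be the values of $t,\ell$ at its centre. Suppose that
\[
K_0\,\eps\log(1/\eps)\le\tau\le8,\qquad |q_t(t_0+\tau,\ell_0)|\le\theta_0 .
\]
Then the flow carries a closed subarc of $\Gamma$ onto an admissible curve $\Gamma'$. Each of the corresponding orbit segments lasts a time $\tau+O(\eps)$, measured in $t$, and satisfies
\begin{equation}\label{eq_count}
c\,\eps\le\int(1-m_2^2)\,dt\le C\eps .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: passage near $\Lambda$.} The $u$-component of $P^{\mathrm{in}}$ is $\zeta$ times a nonvanishing $C^1$ function. Along $\Gamma$, its derivative with respect to $\zeta$ equals that function plus $O(\eps^6)$. Therefore the image of one half of $\Gamma$ contains a curve as in Lemma \ref{lem_passage}. We retain the orbits whose exit time $T$ belongs to
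\[
\mathcal{I}=\left[\tau/\eps,\ \tau/\eps+2\pi/A_2+2\right].
\]
Along them $G=\eps^{-1}+O(1)$ and $\ell=\ell_0+O(\eps)$, by \eqref{eq_slow}. Their exit points are $O(\eps^{10})$-close to $\{v=0\}$ and $O(\eps)$-close to $\{\eps=0\}$, so they lie in the domain of $P^{\mathrm{out}}$. These orbits return to $\Sigma$ at points $(\zeta(T),z(T))$ after a fast time $T+O(1)$. Measured in $t$, this time is $\tau+O(\eps)$.

The lower bound in \eqref{eq_count} holds because $|m_2|\le\frac12$ for a fixed fast time after leaving $\Sigma$. The upper bound follows from \eqref{eq_near} and \eqref{eq_uv}, since $\int(u+v+\eps^2)^2\,ds\le C$ during the passage through the box.

\emph{Step 2: the returning curve.} Let $\Theta(y)$ be the $z$-component of $P^{\mathrm{out}}(\varrho,0,y)$. This is a diffeomorphism between neighbourhoods of $\{\eps=0\}$, and it preserves that set. There it also preserves $t$ and $\ell$, where $\ell=R\e_2$ on $\Lambda$. Indeed, these functions are first integrals of the free body, so they are constant on its strong unstable leaves.

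The orbits of $Y$ in $\{\eps=0\}$ are the level circles of $(t,\ell)$, and they have period $2\pi/A_2$. Hence the field $\widehat Y=\Theta_*Y$ is tangent to $\{\eps=0\}$. It does not vanish there, and its orbits are the circles $\mathcal{C}(t,\ell)$, with the same period. Since $P^{\mathrm{out}}$ is $C^2$ and maps $\{v=0\}$ to $W^u$, Lemmas \ref{lem_passage} and \ref{lem_splitting} give
\begin{equation}\label{eq_return}
\frac{dz}{dT}=\widehat Y(z)+O(\eps^{10}),\qquad \zeta(T)=\eps(T)^3d(z(T))+O(\eps^{10}).
\end{equation}
The second error term is $O(\eps^{10})$ together with its $T$-derivative. Here $\eps(T)=\eps(1+O(\eps))$ is the last coordinate of $z(T)$, and $d\eps(T)/dT=O(\eps)$.

\emph{Step 3: crossing $W^s$.} At the return points $F=O(\eps)$, so $m=w+O(\eps)$. By Step 1, $z(T)$ is therefore $O(\eps)$-close to $\mathcal{C}(t_0+\tau,\ell_0)$. By \eqref{eq_return} and Gronwall's inequality, there is an orbit $z^0(T)$ of $\widehat Y$ on this circle such that $\zeta(T)/\eps(T)^3$ is $O(\eps)$-close to $d(z^0(T))$ in $C^1(\mathcal{I})$.

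By Lemma \ref{lem_zero}, the function $d(z^0(T))$ has a zero at distance at least $1$ from the ends of $\mathcal{I}$, with derivative bounded away from $0$. Its second derivative is uniformly bounded. Consequently $\zeta$ has a nearby zero $T_*$, and
\[
|d\zeta/dT|\ge c\,\eps^3\qquad\text{for }|T-T_*|\le c .
\]
Since $dz/dT$ is bounded, this piece of the returning curve contains a graph over $|\zeta|\le c\,\eps^3$ with $|dz/d\zeta|\le C\eps^{-3}$. Its restriction to $|\zeta|\le\eps(T_*)^{10}$ is the required admissible curve.
\end{proof}

\subsection{Construction of a Cycle of Excursions}

\begin{lemma}\label{lem_cycle}
Let $\K\subset S^2$ be a compact set such that $q(\cdot,\ell)$ is not constant for any $\ell\in\K$. There are $c_1,C_1>0$ with the following property. Let $\sigma\in\{1,-1\}$, and let $\Gamma$ be an admissible curve of sufficiently small size $\eps$ whose centre has $\ell\in\K$. Then the flow carries a closed subarc of $\Gamma$ onto an admissible curve $\Gamma'$, each orbit taking a time between $\frac12$ and $9$. The centres $x$ of $\Gamma$ and $x'$ of $\Gamma'$ satisfy
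\[
\frac{c_1}{\log(1/\eps)}\le\sigma\left(\E(x')-\E(x)\right)\le\frac{C_1}{\log(1/\eps)} .
\]
\end{lemma}

\begin{proof}
For $\ell\in\K$ the function $q_t(\cdot,\ell)$ has zero mean and is not identically zero. By compactness there is $\theta\in(0,\theta_0]$ such that its maximum is at least $\theta$ and its minimum at most $-\theta$, for all $\ell\in\K$.

Let $t_0,\ell_0$ be the values of $t,\ell$ at $x$. Choose $t_*\in[t_0+1,t_0+1+2\pi]$ such that $\sigma q_t(t_*,\ell_0)=\theta/2$. By uniform continuity there is $\Delta\in(0,\frac12)$, depending only on $Q$ and $\theta$, such that
\begin{equation}\label{eq_window}
\theta/4\le\sigma q_t(t,\ell)\le\theta\qquad\text{whenever }|t-t_*|\le\Delta,\ |\ell-\ell_0|\le\Delta .
\end{equation}

Apply Lemma \ref{lem_step} once with $\tau=t_*-t_0$. Then apply it $n$ more times with $\tau=\tau_1$, where
\[
\tau_1=2K_0\,\eps\log(1/\eps),\qquad n=\left\lfloor\frac{\Delta}{4\tau_1}\right\rfloor .
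\]
We check by induction that this is allowed. Every point of each curve obtained so far lies on an orbit which started on $\Gamma$ less than $9$ units of time earlier. By \eqref{eq_slow}, on this orbit $G=\eps^{-1}+O(1)$ and $\ell=\ell_0+O(\eps)$. The first segment ends at time $t_*+O(\eps)$, and each later one lasts at most $2\tau_1$. Thus the later segments, and their prescribed arrival times, lie in the region \eqref{eq_window}. The hypotheses of Lemma \ref{lem_step} therefore hold at every stage. Let $\Gamma'$ be the last curve.

We now integrate \eqref{eq_energy} along the orbit from $\Gamma$ to $x'$. The error term contributes $O(\eps)$ in total. By \eqref{eq_count}, the main term contributes $O(\eps)$ on the first segment. By \eqref{eq_count} and \eqref{eq_window}, on each of the other $n$ segments it contributes an amount with sign $\sigma$ and modulus between $c\,\eps$ and $C\eps$. Finally, $n\eps$ is comparable to $1/\log(1/\eps)$, and $\E$ varies by $O(\eps^3)$ on $\Gamma$. This proves the lemma.
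\end{proof}

\subsection{Construction of Infinite Sequences of Cycles}

By [A3] we may apply Lemma \ref{lem_cycle} with $\K=S^2$, so no control of $\ell$ is needed. Let $c_*=\min\{1,c_1/20\}$, let $E_*$ be large, and let $E$ be as in Theorem \ref{thm_track}.

Fix $R\in SO(3)$. The value of $\E$ at the point $\zeta=0$, $z=(R,0,\eps)$ is continuous in $\eps$ and comparable to $\eps^{-2}$. It therefore equals $E(0)$ for some small $\eps$. Let $\Gamma_0$ be the admissible curve with this centre on which $z$ is constant.

We construct admissible curves $\Gamma_k$ and nested closed arcs $\Gamma_0=\mathcal{A}_0\supset\mathcal{A}_1\supset\cdots$ such that the flow carries $\mathcal{A}_k$ onto $\Gamma_k$. Let $x_k$ be the centre of $\Gamma_k$, let $\eps_k$ be its size, and let $t_k\in\mathbb{R}$ be the time at which $x_k$ is reached, with $t_0=0$. The arrival time is continuous on $\mathcal{A}_k$, and modulo $2\pi$ it is the $t$-coordinate on $\Gamma_k$. So all arrival times are $t_k+O(\eps_k^6)$. Our inductive hypothesis is that
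\begin{equation}\label{eq_induction}
|D_k|\le1,\qquad\text{where }D_k=\E(x_k)-E(t_k).
\end{equation}
It holds for $k=0$. It implies that $\eps_k$ is small and that $\log(1/\eps_k)=\frac12\log E(t_k)+O(1)$.

Given $\Gamma_k$, apply Lemma \ref{lem_cycle} with $\sigma=1$ if $D_k\le0$, and with $\sigma=-1$ otherwise. This produces $\Gamma_{k+1}$ and $\mathcal{A}_{k+1}$, with $\frac13\le t_{k+1}-t_k\le10$. If $E_*$ is large enough,
\[
|E(t_{k+1})-E(t_k)|\le\frac{20c_*}{\log E(t_k)}\le\frac{c_1}{\log(1/\eps_k)}\le\sigma\left(\E(x_{k+1})-\E(x_k)\right)\le\frac12 .
\]
Hence $0\le\sigma(D_{k+1}-D_k)\le1$. By the choice of $\sigma$, \eqref{eq_induction} holds for $k+1$.

The nested compact arcs $\mathcal{A}_k$ have a common point. Its orbit meets $\Gamma_k$ at a time $t_k+O(\eps_k^6)$, and there $|\E-E(t_k)|\le2$. The times $t_k$ tend to infinity with bounded gaps. Since $\E-H$, $\dot H$ and $\dot E$ are bounded, we conclude that $|H(t)-E(t)|\le C_*$ for all $t\ge0$. The orbit lifts from the quotient by the involution to a solution of \eqref{eq_motion} with the same energy. This proves Theorem \ref{thm_track}.

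\section{Proof of Theorem \ref{thm_upper}}\label{sec_upper}

We first show that the time average of $1-m_2^2$ for the free body has a logarithmic modulus of continuity. Let $c_0$ be a Lipschitz constant of $m\mapsto m\times Am$ on the unit ball.

\begin{lemma}\label{lem_average}
There is a function $j:[A_3-A_2,A_1-A_2]\to[0,1]$ such that every solution of $m'=m\times Am$ on $S^2$ satisfies
\begin{equation}\label{eq_average}
\left|\int_0^{s_1}\left(1-m_2^2-j(F)\right)ds\right|\le C\qquad\text{for all }s_1\ge0 .
\end{equation}
Moreover $|j(F)-j(\tilde F)|\le C/\log(1/|F-\tilde F|)$ whenever $0<|F-\tilde F|\le\frac12$.
\end{lemma}

\begin{proof}
Set $j(0)=0$. The level $F=0$ consists of the saddles and of four separatrices on which $1-m_2^2=\sech^2(\lambda s)$, up to a shift of time. So \eqref{eq_average} holds on this level. The two extreme levels consist of centres, and there we set $j=1$.

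Every other level consists of two periodic orbits, which are exchanged by the symmetry $m\mapsto(-m_1,m_2,-m_3)$. Let $j(F)$ be the time average of $1-m_2^2$ on either of them. The left-hand side of \eqref{eq_average} is then at most twice the integral of $1-m_2^2$ over one period, and we claim that this integral is uniformly bounded. For $F$ away from $0$ the period itself is bounded, because the centres are nondegenerate. For $F$ near $0$, in each period the orbit spends a bounded time outside fixed small neighbourhoods of the saddles, and it visits these neighbourhoods twice. During a visit $[s_-,s_+]$, its distance to the saddle is at most $C(e^{-c(s-s_-)}+e^{-c(s_+-s)})$. This proves the claim, and hence \eqref{eq_average}.

On the quarter circle from $\e_2$ to $\e_i$, where $i=1,3$, we have $F=(A_i-A_2)\sin^2\psi$ in terms of the angle $\psi$ from $\e_2$. Two levels with $|F-\tilde F|=\mu$ therefore contain points at distance at most $C\mu^{1/2}$. Their orbits remain $C\mu^{1/4}$-close up to the time $s_1=(4c_0)^{-1}\log(1/\mu)$. Applying \eqref{eq_average} to both orbits gives $|j(F)-j(\tilde F)|\le C/s_1+C\mu^{1/4}$, as required.
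\end{proof}

\begin{lemma}\label{lem_period}
If a solution of \eqref{eq_motion} has $G(t_0)=G_0$ sufficiently large, then
\[
|\E(t_0+2\pi)-\E(t_0)|\le\frac{C}{\log G_0}.
\]
\end{lemma}

\begin{proof}
Let $\ell_0,F_0$ be the values of $\ell,F$ at $t_0$. By \eqref{eq_slow}, on $[t_0,t_0+2\pi]$ we have $G=G_0+O(1)$, $\ell=\ell_0+O(1/G_0)$ and $F=F_0+O(1/G_0)$. In the time $s=G_0(t-t_0)$,
\[
\frac{dm}{ds}=m\times Am+O(1/G_0).
\]
Divide the period into $O(G_0/\log G_0)$ intervals of $s$-length at most $(2c_0)^{-1}\log G_0$. On each of them, Gronwall's inequality shows that $m$ is $O(G_0^{-1/2})$-close to a solution of the Euler equation on a level $F_0+O(1/G_0)$. By both parts of Lemma \ref{lem_average}, the $s$-integral of $1-m_2^2-j(F_0)$ over such an interval, or over any initial part of it, is $O(1)$. Summing, and using $dt=ds/G_0$, we obtain
\[
\Pi(t):=\int_{t_0}^t\left(1-m_2^2-j(F_0)\right)dt=O(1/\log G_0)\qquad\text{for }t_0\le t\le t_0+2\pi .
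\]
Since $q_t(\cdot,\ell_0)$ has zero mean, \eqref{eq_energy} gives
\[
\E(t_0+2\pi)-\E(t_0)=\frac{3\kappa}{2}\int_{t_0}^{t_0+2\pi}q_t(t,\ell_0)\,\dot\Pi(t)\,dt+O(1/G_0).
\]
An integration by parts completes the proof.
\end{proof}

Now fix a solution, and write $H_n=H(2\pi n)$. Choose $H_*$ so large that Lemma \ref{lem_period} applies whenever $H(t_0)\ge H_*$. If $H_n\ge H_*$, then the values $\E_n=\E(2\pi n)$ satisfy $|\E_{n+1}-\E_n|\le C/\log\E_n$, and therefore
\[
\E_{n+1}\log\E_{n+1}-\E_n\log\E_n\le C .
\]
Given $n$ with $H_n\ge H_*$, let $n_0\ge0$ be the least index such that $H_k\ge H_*$ for all $n_0\le k\le n$. Since $\dot H$ is bounded, $H_{n_0}\le\max\{H_0,H_*+C\}$. Summing from $n_0$ to $n$ gives
\[
\E_n\log\E_n\le C'+Cn ,
\]
where $C'$ depends on $H_0$ but $C$ does not. As $\E-H$ and $\dot H$ are bounded, Theorem \ref{thm_upper} follows.

\section{Proof of Theorem \ref{thm_circ}}\label{sec_circ}

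For $\ecc=0$ we have $\dot Q=[\n_\times,Q]$. By Lemma \ref{lem_clebsch} and \eqref{eq_work},
\[
\dot H=\tr([\n_\times,Q]J)=-\tr(Q[\n_\times,J])=\n\cdot\dot L .
\]
Thus $H-L\cdot\n$ is constant along solutions.

We first prove (i). By Lemma \ref{lem_kepler}, we may apply Lemma \ref{lem_cycle} with
\[
\K=\left\{\ell\in S^2:|\ell\cdot\n|\le\cos(\eta/2)\right\}.
\]
Choose $R$ such that $Rw\cdot\n=\cos(3\eta/4)$. Let $\Gamma_0$ be the admissible curve on which $z=(R,0,1/G_0)$ is constant. Its points have $G=G_0$ and obliquity $3\eta/4+O(1/G_0)$, which is less than $\eta$. Apply Lemma \ref{lem_cycle} repeatedly with $\sigma=-1$. We obtain curves $\Gamma_k$, and we denote by $G_k,\ell_k,H_k,\E_k$ the values of $G,\ell,H,\E$ at their centres.

The centre of $\Gamma_k$ lies on an orbit issuing from $\Gamma_0$. The first integral therefore gives $|H_k-H_0|\le G_k+G_0+O(1)$. On admissible curves $F=O(1/G)$, and so $H=\frac12A_2G^2+O(G)$. It follows that $G_k=G_0+O(1)$, uniformly in $k$. Using the first integral once more,
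\[
\ell_k\cdot\n=\cos(3\eta/4)+\frac{\E_k-\E_0}{G_0}+O(1/G_0).
\]
Each cycle decreases $\E_k$ by at least $c/\log G_0$. Hence $\ell_k\cdot\n<\cos(\eta/2)$ for every $k$, and the construction can be continued as long as $\ell_k\cdot\n>-\cos\eta$. This inequality must fail for some $k\le CG_0\log G_0$.

The orbit from $\Gamma_0$ to the centre of this $\Gamma_k$ ends with obliquity at least $\pi-\eta$, after a time at most $9k$. It meets the intermediate curves at intervals of time at most $9$. By \eqref{eq_slow}, it satisfies $G=G_0+O(1)$ throughout. This proves (i).

To prove (ii), suppose that $L\cdot\n$ decreases from a value at least $G_0\cos\eta$ to $0$. Then $H$ decreases by at least $G_0\cos\eta$. Since $\cos\eta>\frac12$ and $\E-H$ is bounded, there is an earlier first time $t_1$ at which $|\E(t_1)-\E(0)|=G_0/2$. On $[0,t_1]$ we have $G\ge cG_0$. By Lemma \ref{lem_period}, each complete period in this interval changes $\E$ by at most $C/\log G_0$, and the remaining part of a period changes it by $O(1)$. Therefore $t_1\ge cG_0\log G_0$. This completes the proof of Theorem \ref{thm_circ}.

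\end{document}
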